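\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Lat}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ip}[2]{\langle #1 , #2 \rangle}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{The propositional logic of Hilbert space is decidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We give an algorithm that decides whether an identity holds in the ortholattice of closed subspaces of an infinite-dimensional Hilbert space. It reads each join both as a colimit and, through the dagger, as a limit, and normalises the two readings until they are compatible. We further show that:
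  the problem can be solved in polynomial space;
  the same identities govern real and quaternionic Hilbert space and every von Neumann algebra that is not finite;
  identities between bounded operators remain decidable when projections onto kernels are allowed;
  no finite set of identities axiomatises the logic.
\end{abstract}

\section{Introduction}

The propositional logic of Hilbert space interprets propositions as closed subspaces of $\ell^2$, and the connectives as intersection, closed span and orthogonal complement. Its laws are the identities that these operations satisfy. They are of interest in several subjects.
\begin{itemize}
  \item In the \emph{foundations of quantum theory}, closed subspaces have represented experimental propositions since Birkhoff and von Neumann~\cite{bvn}. The orthomodular law is far from the only law they obey: infinite families of further ones have been found~\cite{godowski,mayet,megillpavicic}, without a complete list emerging.

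  \item In \emph{operator algebra}, these are the identities common to the projection lattices of all von Neumann algebras.

  \item In \emph{category theory}, they are the laws of dagger kernels~\cite{heunenjacobs} in the category of Hilbert spaces.
\end{itemize}
It is a long-standing problem whether there is an algorithm that recognises these laws, or even an effective axiomatisation of them; see for example~\cite{dallachiaragiuntini}. Three things make it difficult.
\begin{itemize}
  \item There is no \emph{finite-dimensional model property}. The modular law holds in every $\C^n$ and fails in $\ell^2$.

  \item There are no \emph{norm bounds}. A vector in a join $a\vee b$ is only a limit of sums $x_k+y_k$ with $x_k\in a$ and $y_k\in b$, and the summands may be unbounded. In a nested term each summand needs approximations of its own.

  \item A nearby problem is \emph{undecidable}: no algorithm recognises the valid implications between identities~\cite{fritz}.
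\end{itemize}

We prove that the laws are nevertheless decidable. The method has a parallel in Heunen and Karvonen's theory of dagger limits~\cite{heunenkarvonen}. In a dagger category a limit is also a colimit of the daggered diagram, the two structures should be normalised so as to be compatible, and polar decomposition is a means of doing so. Joins likewise have two descriptions. As a colimit, a join is generated by its summands, and this involves a closure. Its daggered description is a preimage, which involves no analysis at all. We record both descriptions in finitely many matrices, and adjust them using the dagger and polar decomposition. When no further adjustment is possible, every approximation that a counterexample calls for can be supplied.

Section~\ref{sec:logic} recalls what we need about dagger limits. Section~\ref{sec:systems} turns a term into a system of orthogonality and density conditions. Section~\ref{sec:normalisation} brings any system into a normal form, and Section~\ref{sec:completeness}, the heart of the proof, solves normal systems. Section~\ref{sec:decidability} deduces decidability, together with a complexity bound. Section~\ref{sec:operators} extends the algorithm from subspaces to operators, and Section~\ref{sec:axioms} shows that finitely many axioms cannot suffice.

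The closest earlier work concerns the modular case. Dunn, Hagge, Moss and Wang~\cite{dhmw} showed that the logic of each $\C^n$ is decidable. Herrmann~\cite{herrmann} showed that the identities common to all $\C^n$ are those of any factor of type $\mathrm{II}_1$, and are decidable too. Herrmann and Ziegler~\cite{herrmannziegler} studied the complexity of these problems. Witnessing a nonzero value of a term by vectors attached to its subterms, as in Section~\ref{sec:systems}, is a device from that literature, where finitely many vectors are enough. One of our three normalising moves is the facial reduction of Borwein and Wolkowicz~\cite{borweinwolkowicz}. What is new is the treatment of closures, which is what separates $\ell^2$ from the modular case.

\section{Subspaces and dagger limits}\label{sec:logic}

Hilbert spaces are complex unless stated otherwise, inner products are linear in the second variable, and $f^\dag$ is the adjoint of $f$. A subspace need not be closed. A matrix is \emph{positive} when it is positive semidefinite.

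\begin{definition}
  Write $\Lat(H)$ for the set of closed subspaces of a Hilbert space $H$, with operations $a\wedge b=a\cap b$, $a\vee b=\overline{a+b}$ and $a^\perp$, and constants $0$ and $1=H$. A \emph{term} is built from variables with these operations and constants. An identity $s=t$ is a \emph{law} when it holds for all values of the variables in $\Lat(\ell^2)$.
\end{definition}

Closed subspaces $a$ and $b$ are equal exactly when $(a\vee b)\wedge(a\wedge b)^\perp=0$. So it is enough to decide whether a given term can take a nonzero value.

A \emph{dagger kernel} of a bounded linear map $f$ is an isometry $k$ onto $\ker f$. It is a dagger limit in the sense of~\cite{heunenkarvonen}, and is unique up to a unitary, so that the projection $kk^\dag$ depends only on $f$. Complements are dagger kernels and meets are dagger intersections. A join is the closed image of the map $a\oplus b\to H$. The next two lemmas are the standard facts that let us handle closed images. The first passes from the colimit description to the limit description.

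\begin{lemma}\label{lem:dagger}
  If $f\colon H\to K$ is bounded and $X\subseteq H$ is a subspace, then
  \[
    \overline{fX}^{\,\perp}=\{z\in K \mid f^\dag z\in X^\perp\}.
  \]
\end{lemma}
\begin{proof}
  This is the equation $\ip{z}{fx}=\ip{f^\dag z}{x}$.
\end{proof}

The second uses polar decomposition to discard a common positive factor, which need not be invertible, and keep a partial isometry. It is a case of Douglas's factorisation lemma~\cite{douglas}.

\begin{lemma}\label{lem:polar}
  If bounded maps $f$ and $g$ out of the same Hilbert space satisfy $\norm{fx}=\norm{gx}$ for all $x$, then $g=pf$ for a partial isometry $p$.
\end{lemma}
\begin{proof}
  We have $f^\dag f=g^\dag g$. Hence the polar decompositions are $f=p_1|f|$ and $g=p_2|f|$, where both $p_1$ and $p_2$ have the closed image of $|f|$ as initial space. Take $p=p_2p_1^\dag$.
\end{proof}

Elements of $H^n$ are columns of $n$ vectors, called their \emph{entries}. A scalar $m\times n$ matrix $A$ acts as a map $H^n\to H^m$, whose adjoint is given by the conjugate transpose $A^\dag$. The notation $\ker A$ always refers to the kernel in $\C^n$.

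\section{Systems}\label{sec:systems}

What does it take for a vector to lie in the value of a term? To lie in $a\vee b$, it must be approximated by the images of pairs $(x,y)\in a\times b$ under the matrix $(1\;\;1)$. If complements are applied only to variables, the sole further requirement is that all vectors used for a variable $p$ are orthogonal to all vectors used for $p^\perp$. The following definition allows arbitrary matrices in both kinds of condition.

\begin{definition}\label{def:system}
  A \emph{system} consists of a finite tree with root $o$, together with:
  \begin{itemize}
    \item for each vertex $\sigma$, an integer $n_\sigma\geq0$ and a matrix $B_\sigma$ with $n_\sigma$ columns;
    \item for each vertex $\tau$ with parent $\sigma$, a matrix $A_\tau$ with $n_\sigma$ columns and as many rows as $B_\tau$;
    \item for all vertices $\sigma$ and $\rho$, possibly equal, a linear space $\cN_{\sigma\rho}$ of $n_\sigma\times n_\rho$ matrices, such that $\cN_{\sigma\rho}^\dag=\cN_{\rho\sigma}$.
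  \end{itemize}
  A \emph{model} in a Hilbert space $H$ is a family of subspaces $X_\sigma\subseteq H^{n_\sigma}$ satisfying:
  \begin{description}
    \item[orthogonality] $X_\sigma\perp NX_\rho$ for all $\sigma,\rho$ and all $N\in\cN_{\sigma\rho}$;
    \item[density] $A_\tau X_\sigma\subseteq\overline{B_\tau X_\tau}$ whenever $\tau$ is a child of $\sigma$.
  \end{description}
  A \emph{solution} is a model with $B_oX_o\neq0$.
\end{definition}

In algorithms, each $\cN_{\sigma\rho}$ is given by a finite spanning list. A solution in $H$ is also a solution in any Hilbert space containing $H$.

\begin{example}\label{ex:shift}
  Let the root have a single child $\tau$. Put $n_o=1$, $n_\tau=2$, $B_o=A_\tau=(1)$ and $B_\tau=(1\;\;{-1})$, and
  \[
    \cN_{oo}=0,\qquad \cN_{o\tau}=\C\,(0\;\;1),\qquad \cN_{\tau\tau}=\C\diag(1,-1).
  \]
  Orthogonality says that $X_\tau$ is the graph of an isometry $s$ defined on a subspace, and that $X_o$ is orthogonal to the image of $s$. Density says that $X_o$ lies in the closed image of $1-s$.

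  There is no finite-dimensional solution. Any $v\in X_o$ would be of the form $x-sx$, and then $\norm{x}^2=\norm{v}^2+\norm{sx}^2$ forces $v=0$. In $\ell^2$ the unilateral shift gives a solution, because $1-s$ then has dense image.
\end{example}

\begin{proposition}\label{prop:translation}
  From a term $t$ one can compute in polynomial time a system, given by integer matrices, that has a solution in a Hilbert space $H$ if and only if $t$ takes a nonzero value in $\Lat(H)$.
\end{proposition}
\begin{proof}
  By De Morgan's laws we may assume that complements are applied only to variables. Take the syntax tree of $t$, whose leaves are labelled $p$, $p^\perp$, $0$ or $1$.
  \begin{itemize}
    \item At a leaf or a meet $\sigma$, put $n_\sigma=1$ and $B_\sigma=(1)$. Both children of a meet get $A_\tau=(1)$.
    \item At a join $\sigma$, put $n_\sigma=2$ and $B_\sigma=(1\;\;1)$. Its children get $A_\tau=(1\;\;0)$ and $A_\tau=(0\;\;1)$ respectively.
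    \item Put $\cN_{\sigma\rho}=\C$ if one of $\sigma,\rho$ is labelled by a variable and the other by its complement, or if $\sigma=\rho$ is labelled $0$. Otherwise put $\cN_{\sigma\rho}=0$.
  \end{itemize}

  Suppose the variables have values in $\Lat(H)$. At a leaf or meet let $X_\sigma$ be the value of the subterm $\sigma$, and at a join let it be the product of the values of the two children. Then $\overline{B_\sigma X_\sigma}$ is always the value of $\sigma$. So this is a model, and it is a solution if the value of $t$ is nonzero.

  Conversely, given a solution, assign to $p$ the closed span of all $X_\sigma$ with $\sigma$ labelled $p$. By orthogonality, $X_\sigma$ is contained in the value of $\sigma$ for every leaf. By density and induction, $\overline{B_\sigma X_\sigma}$ is contained in the value of $\sigma$ for every vertex. Thus the value of $t$ is nonzero.
\end{proof}

\section{Normalisation}\label{sec:normalisation}

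A system may have consequences that its matrices do not display. The following moves make three kinds of consequence explicit.

\begin{definition}\label{def:moves}
  A \emph{move} is one of the following changes to a system.
  \begin{description}
    \item[dagger move] Let $\tau$ be a child of $\sigma$, and let $\rho$ be any vertex. Suppose that a matrix $W$ satisfies $B_\tau^\dag W\in\cN_{\tau\rho}$ but $A_\tau^\dag W\notin\cN_{\sigma\rho}$. Adjoin $A_\tau^\dag W$ to $\cN_{\sigma\rho}$, and its dagger to $\cN_{\rho\sigma}$.

    \item[kernel move] Let $\tau$ be any vertex. Suppose that $N\in\cN_{\tau\tau}$ is positive and nonzero, and let $K$ be a matrix whose columns form a basis of $\ker N$. Replace $n_\tau$ by $\dim\ker N$, replace $B_\tau$ by $B_\tau K$, and replace $A_\upsilon$ by $A_\upsilon K$ for each child $\upsilon$ of $\tau$. Replace $\cN_{\tau\tau}$ by $K^\dag\cN_{\tau\tau}K$, and for $\rho\neq\tau$ replace $\cN_{\tau\rho}$ and $\cN_{\rho\tau}$ by $K^\dag\cN_{\tau\rho}$ and $\cN_{\rho\tau}K$.

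    \item[polar move] Let $\tau$ be a child of $\sigma$. Suppose that a row vector $F$ does not vanish on $\ker B_\tau$, and that
    \[
      F^\dag F\leq N+B_\tau^\dag B_\tau
    \]
    for some self-adjoint $N\in\cN_{\tau\tau}$. Increase $n_\sigma$ by one, and replace $B_\tau$ and $A_\tau$ by
    \[
      \begin{pmatrix}B_\tau\\F\end{pmatrix}
      \qquad\text{and}\qquad
      \begin{pmatrix}A_\tau&0\\0&1\end{pmatrix}.
    \]
    Pad $B_\sigma$, the matrices $A_\upsilon$ of the other children of $\sigma$, and the matrices in all $\cN_{\sigma\rho}$ and $\cN_{\rho\sigma}$ with zeros in the new coordinate.
  \end{description}
  A system is \emph{normal} when no move applies.
\end{definition}

\begin{theorem}\label{thm:normalisation}
  Moves do not change whether a system has a solution in a given Hilbert space. Every sequence of moves is finite, so every system can be made normal.
\end{theorem}

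\begin{example}
  Suppose that $B_\tau=(1\;\;1)$, and that $\cN_{\tau\tau}$ consists of the matrices with zero diagonal. Then first entries of elements of $X_\tau$ are orthogonal to second entries. Some $N\in\cN_{\tau\tau}$ has $N+B_\tau^\dag B_\tau=1$, so the polar move applies with $F=(1\;\;0)$. It hands the first summand to the parent, reflecting the fact that a sum of orthogonal closed subspaces is closed.
\end{example}

\begin{example}
  The system of Example~\ref{ex:shift} is normal. The two rows of $B_\tau^\dag W$ are opposite, so this matrix lies in $\cN_{\tau\tau}$ or $\cN_{\tau o}$ only if $W=0$. There is clearly no kernel move. Finally, $c\diag(1,-1)+B_\tau^\dag B_\tau$ has determinant $-c^2$, so it is positive only for $c=0$, which rules out a polar move.
\end{example}

The two halves of the theorem are proved separately.

\begin{lemma}\label{lem:sound}
  A system has a solution in $H$ before a move if and only if it has one afterwards.
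\end{lemma}
\begin{proof}
  For a dagger move, take a model of the old system and $x\in X_\rho$. Then $B_\tau^\dag Wx\perp X_\tau$. By Lemma~\ref{lem:dagger} and density, $Wx\perp A_\tau X_\sigma$, that is, $A_\tau^\dag Wx\perp X_\sigma$. So the two systems have the same models.

  For a kernel move, every $x\in X_\tau$ in an old model has $\ip{x}{Nx}=0$, hence $Nx=0$, and hence $x=Kx'$ for a unique $x'$. The equation $X_\tau=KX'_\tau$ therefore matches old solutions with new ones.

  For a polar move, a new solution gives an old one by dropping the new entry from the elements of $X_\sigma$. Conversely, take an old solution. Choose a matrix $C$ with $F^\dag F+C^\dag C=N+B_\tau^\dag B_\tau$. By orthogonality,
  \[
    \norm{Fx}^2+\norm{Cx}^2=\norm{B_\tau x}^2\qquad(x\in\overline{X_\tau}).
  \]
  Apply Lemma~\ref{lem:polar} to $x\mapsto B_\tau x$ and $x\mapsto(Fx,Cx)$. The first component of the resulting partial isometry is a bounded map $q$ with $Fx=qB_\tau x$ on $X_\tau$. Replace $X_\sigma$ by $\{(u,qA_\tau u)\mid u\in X_\sigma\}$. If $x_j\in X_\tau$ and $B_\tau x_j\to A_\tau u$, then $Fx_j\to qA_\tau u$, which is the new density condition at $\tau$. No other condition involves the new entry.
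\end{proof}

\begin{lemma}\label{lem:termination}
  Consider a system with $k$ vertices, and put $d=\sum_\sigma n_\sigma$. Any sequence of moves starting from it has length at most $5(dk)^3$. Along the sequence each $n_\tau$ stays at most $d$, and each $B_\tau$ gains at most $d$ rows.
\end{lemma}
\begin{proof}
  Consider a finite sequence of moves. Write $n^0_\tau$ for the initial value of $n_\tau$, and $\pi_\tau$ for the number of polar moves that add a row to $B_\tau$. Each of these lowers $\dim\ker B_\tau$ by one. That dimension starts at most at $n_\tau^0$, and the only moves that raise it are the polar moves at children of $\tau$, each by one. By induction from the leaves,
  \[
    \pi_\tau\;\leq\; n^0_\tau+\sum_{\upsilon\text{ child of }\tau}\pi_\upsilon\;\leq\;\sum_{\rho\text{ in the subtree at }\tau}n^0_\rho\;\leq\; d.
  \]
  The second expression also bounds $n_\tau$ throughout, as well as the number of kernel moves at $\tau$, since each of those lowers $n_\tau$. So there are at most $2dk$ kernel and polar moves in all. A dagger move raises $\sum_{\sigma,\rho}\dim\cN_{\sigma\rho}$, which never exceeds $(dk)^2$, so at most $(dk)^2$ dagger moves occur consecutively. The length is therefore at most $2dk+(2dk+1)(dk)^2\leq5(dk)^3$.
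\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:normalisation}]
  Combine Lemmas~\ref{lem:sound} and~\ref{lem:termination}.
\end{proof}

\section{Completeness}\label{sec:completeness}

A system with $B_o=0$ has no solution. For normal systems this is the only obstruction.

\begin{theorem}\label{thm:completeness}
  A normal system with $B_o\neq0$ has a solution in $\ell^2$.
\end{theorem}

Fix a normal system for the rest of this section. The solution will be a union of finite-dimensional stages, each adding one approximation. It is not enough that every stage satisfies orthogonality, because that may leave no room for later approximations. Each stage must also satisfy the daggered form of density suggested by Lemma~\ref{lem:dagger}.

\begin{definition}\label{def:configuration}
  A \emph{configuration} is a finite-dimensional vector space $V$ with subspaces $X_\sigma\subseteq V^{n_\sigma}$. Its \emph{obstruction spaces} $Z_\sigma\subseteq V^{n_\sigma}$ are defined by recursion from the leaves:
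  \begin{equation}\label{eq:Z}
    Z_\sigma=\sum_\rho\cN_{\sigma\rho}X_\rho+\sum_{\tau\text{ child of }\sigma}A_\tau^\dag\{z\mid B_\tau^\dag z\in Z_\tau\}.
  \end{equation}
  Here $\cN_{\sigma\rho}X_\rho$ is the span of all products $Nx$. A configuration with an inner product on $V$ is \emph{compatible} when $X_\sigma\perp Z_\sigma$ for every $\sigma$.
\end{definition}

Formula~\eqref{eq:Z} uses only sums, images and preimages under scalar matrices, and does not mention an inner product. Hence the obstruction spaces of a direct sum of configurations are the direct sums of their obstruction spaces, whether or not the summands are orthogonal.

\begin{lemma}\label{lem:adjoin}
  Let $(V,X)$ be a configuration and $\tau$ a vertex. Let $V'\supseteq V$ be a vector space, and suppose that the entries of $x\in(V')^{n_\tau}$ form a basis of $V'$ modulo $V$. Put $X'_\tau=X_\tau+\C x$, and $X'_\rho=X_\rho$ for $\rho\neq\tau$. Then the obstruction spaces of $(V',X')$ are
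  \[
    Z'_\rho=Z_\rho+\cN_{\rho\tau}x.
  \]
\end{lemma}
\begin{proof}
  The configuration $(V',X')$ is the direct sum of $(V,X)$ and the configuration spanned by the entries of $x$, so we may assume that $V=0$. Every element of $(V')^m$ is then $Wx$ for a unique $m\times n_\tau$ matrix $W$.

  We use induction from the leaves. The first sum in~\eqref{eq:Z} for $Z'_\rho$ is $\cN_{\rho\tau}x$. Let $\upsilon$ be a child of $\rho$, and suppose that $B_\upsilon^\dag Wx\in Z'_\upsilon=\cN_{\upsilon\tau}x$. Then $B_\upsilon^\dag W\in\cN_{\upsilon\tau}$. As no dagger move applies, $A_\upsilon^\dag W\in\cN_{\rho\tau}$. So the second sum contributes nothing more.
\end{proof}

The conditions between a new element and the old ones are thus linear in the new element. Its conditions with itself are quadratic, and the absence of kernel and polar moves lets us meet them with a correction in fresh directions. The correction may be very large, but its image under $B_\tau$ is small.

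\begin{lemma}\label{lem:correction}
  Let $B$ be a matrix with $n$ columns and let $\cN=\cN^\dag$ be a linear space of $n\times n$ matrices. Let $w\in V^n$ for an inner product space $V$. Assume that for every self-adjoint $N\in\cN$:
  \begin{enumerate}
    \item[(i)] if $N\geq0$, then $N=0$;
    \item[(ii)] if $N+B^\dag B\geq0$, then $\ip{w}{Nw}=0$.
  \end{enumerate}
  Then for every $\varepsilon>0$ there is $e\in(\C^n)^n$ whose entries form a basis of $\C^n$, such that $\norm{Be}<\varepsilon$ and $\ip{e}{Ne}=-\ip{w}{Nw}$ for all $N\in\cN$.
\end{lemma}
\begin{proof}
  Let $\mathcal S$ be the real vector space of self-adjoint elements of $\cN$. For a self-adjoint $n\times n$ matrix $G$ and $s\in\R$, put
  \[
    \Phi(G,s)=\big(N\mapsto\tr(NG),\ \tr(B^\dag BG)+s\big)\in\mathcal S^*\times\R.
  \]
  This linear map is surjective. So the image $\Omega$ of $\{(G,s)\mid G\text{ positive definite},\ s>0\}$ is a nonempty open convex cone. We claim that it contains the point
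  \[
    \omega=\big(N\mapsto-\ip{w}{Nw},\ \varepsilon^2\big).
  \]
  If not, some nonzero linear functional is nonnegative on $\Omega$ and nonpositive at $\omega$. That is, there is a nonzero pair $(N,c)\in\mathcal S\times\R$ with
  \[
    \tr\big((N+cB^\dag B)G\big)+cs\geq0
    \qquad\text{and}\qquad
    c\varepsilon^2\leq\ip{w}{Nw}
  \]
  for all positive definite $G$ and all $s>0$. The first inequality gives $c\geq0$ and $N+cB^\dag B\geq0$. If $c=0$, then $N=0$ by (i), a contradiction. If $c>0$, then (ii) applied to $N/c$ gives $\ip{w}{Nw}=0$, contradicting the second inequality.

  So $\omega=\Phi(G,s)$ for some positive definite $G$ and some $s>0$. Let the entries of $e$ be the rows of $G^{1/2}$. They form a basis, and $\ip{e}{Me}=\tr(MG)$ for every $n\times n$ matrix $M$. Thus $\norm{Be}^2=\varepsilon^2-s$, and the required equation holds on $\mathcal S$, which spans $\cN$.
\end{proof}

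\begin{lemma}\label{lem:extension}
  Let $(V,X)$ be a compatible configuration, $\tau$ a child of $\sigma$, $u\in X_\sigma$, and $\varepsilon>0$. There are a finite-dimensional inner product space $V'\supseteq V$ and $x\in(V')^{n_\tau}$ with $\norm{B_\tau x-A_\tau u}<\varepsilon$, such that adjoining $x$ to $X_\tau$ gives a compatible configuration on $V'$.
\end{lemma}
\begin{proof}
  Abbreviate $A=A_\tau$, $B=B_\tau$ and $n=n_\tau$. By Lemma~\ref{lem:dagger}, the orthogonal complement of $B(Z_\tau^\perp)$ is $\{z\mid B^\dag z\in Z_\tau\}$. For such $z$ we have $A^\dag z\in Z_\sigma$, so $\ip{z}{Au}=0$ by compatibility. As $V$ is finite-dimensional, there is therefore $w\in V^n$ with
  \[
    w\perp Z_\tau\qquad\text{and}\qquad Bw=Au.
  \]

  We check the hypotheses of Lemma~\ref{lem:correction} for $\cN_{\tau\tau}$, $B$ and $w$. Condition (i) holds because no kernel move applies. For (ii), let $N\in\cN_{\tau\tau}$ be self-adjoint with $S=N+B^\dag B\geq0$. Every row $F$ of $S^{1/2}$ satisfies $F^\dag F\leq S$, and so vanishes on $\ker B$ because no polar move applies. Hence $S$, and with it $N$, vanishes on $\ker B$. Since $N$ is self-adjoint, it follows that $N=B^\dag MB$ for a self-adjoint matrix $M$. Because no dagger move applies with $\rho=\tau$ and $W=MB$, we have $A^\dag MB\in\cN_{\sigma\tau}$. Taking daggers gives $B^\dag MA\in\cN_{\tau\sigma}$, so that $B^\dag MAu\in Z_\tau$. Therefore
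  \[
    \ip{w}{Nw}=\ip{w}{B^\dag MBw}=\ip{w}{B^\dag MAu}=0.
  \]

  Take $e$ from Lemma~\ref{lem:correction}, let $V'$ be the orthogonal direct sum $V\oplus\C^n$, and put $x=w+e$. Then $\norm{Bx-Au}=\norm{Be}<\varepsilon$. The entries of $x$ form a basis of $V'$ modulo $V$, so Lemma~\ref{lem:adjoin} gives $Z'_\rho=Z_\rho+\cN_{\rho\tau}x$. Compatibility of the new configuration now amounts to four statements.
  \begin{itemize}
    \item $X_\rho\perp Z_\rho$ for all $\rho$. This is the hypothesis.
    \item $x\perp Z_\tau$. Indeed $w\perp Z_\tau$, and the entries of $e$ are orthogonal to $V$.
    \item $X_\rho\perp\cN_{\rho\tau}x$ for all $\rho$. This is equivalent to $x\perp\cN_{\tau\rho}X_\rho$, and $\cN_{\tau\rho}X_\rho\subseteq Z_\tau$.
    \item $x\perp\cN_{\tau\tau}x$. Indeed $\ip{x}{Nx}=\ip{w}{Nw}+\ip{e}{Ne}=0$ for $N\in\cN_{\tau\tau}$. \qedhere
  \end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:completeness}]
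  No kernel move applies at the root, so Lemma~\ref{lem:correction} applies to $\cN_{oo}$ with $B=0$ and $w=0$. It gives $e$ with $e\perp\cN_{oo}e$ whose entries form a basis of $V_0=\C^{n_o}$. Put $X_o=\C e$ and $X_\sigma=0$ for $\sigma\neq o$. By Lemma~\ref{lem:adjoin} with $V=0$ we have $Z_o=\cN_{oo}e$, so this configuration is compatible. Also $B_oe\neq0$, because $B_o\neq0$ and the entries of $e$ are linearly independent.

  Now apply Lemma~\ref{lem:extension} repeatedly, to get compatible configurations on $V_0\subseteq V_1\subseteq\cdots$. Call $e$ and the elements adjoined later the \emph{generators}. Each generator $u\in X_\sigma$ creates countably many tasks: for every child $\tau$ of $\sigma$ and every $j\geq1$, apply the lemma to $u$, $\tau$ and $\varepsilon=1/j$. By dovetailing, we can arrange that every task is eventually carried out.

  Let $H$ be the completion of $\bigcup_jV_j$, and let $X_\sigma$ now denote the span of all generators at $\sigma$. Orthogonality holds because it holds at every stage, where $\cN_{\sigma\rho}X_\rho\subseteq Z_\sigma$. Density holds on generators by construction, and hence on their span. Since $B_oe\neq0$, this is a solution. The space $H$ is separable, and so embeds isometrically in $\ell^2$.
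\end{proof}

\begin{corollary}\label{cor:criterion}
  The following are equivalent for any system:
  \begin{enumerate}
    \item[(i)] it has a solution in $\ell^2$;
    \item[(ii)] it has a solution in some Hilbert space;
    \item[(iii)] no sequence of moves leads to a system with $B_o=0$;
    \item[(iv)] some sequence of moves leads to a normal system with $B_o\neq0$.
  \end{enumerate}
\end{corollary}
\begin{proof}
  The implication (i)$\Rightarrow$(ii) is trivial, and (ii)$\Rightarrow$(iii)$\Rightarrow$(iv) follow from Theorem~\ref{thm:normalisation}. For (iv)$\Rightarrow$(i), use Theorem~\ref{thm:completeness} and Lemma~\ref{lem:sound}.
\end{proof}

\section{Decidability}\label{sec:decidability}

\begin{theorem}\label{thm:main}
  There is an algorithm that decides whether an identity holds in $\Lat(\ell^2)$.
\end{theorem}

In particular, the logic has a recursive axiomatisation. The moves may introduce irrational numbers, which we handle with Tarski's theorem that the first-order theory of the ordered field $\R$ is decidable~\cite{tarski}. The parameter in the next lemma is for use in Section~\ref{sec:operators}.

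\begin{lemma}\label{lem:firstorder}
  Consider a system whose matrices, including spanning lists for the spaces $\cN_{\sigma\rho}$, have entries that are polynomials over $\Q(i)$ in a real parameter $\lambda$. One can compute a first-order formula over $\R$ that holds of $\lambda$ exactly when the corresponding system has a solution in $\ell^2$.
\end{lemma}
\begin{proof}
  We express condition (iii) of Corollary~\ref{cor:criterion}. Lemma~\ref{lem:termination} bounds the length of a sequence of moves and the sizes of its matrices, independently of $\lambda$. Each move adds at most two matrices to the spanning lists. So one can list the finitely many possibilities for the kinds of move, the vertices at which they are made, and the sizes of the matrices. For each possibility, take the real and imaginary parts of all matrix entries as variables. The requirements of Definition~\ref{def:moves} and the equation $B_o=0$ are first-order conditions on these variables.
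\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Given $s=t$, apply Proposition~\ref{prop:translation} to $(s\vee t)\wedge(s\wedge t)^\perp$. The identity holds exactly when the resulting system has no solution in $\ell^2$. This is decidable by Lemma~\ref{lem:firstorder} and Tarski's theorem.
\end{proof}

\begin{corollary}\label{cor:others}
  The following ortholattices all satisfy the same decidable set of identities:
  \begin{itemize}
    \item the closed subspaces of any infinite-dimensional real, complex or quaternionic Hilbert space;
    \item the projections of any von Neumann algebra that is not finite.
  \end{itemize}
\end{corollary}
\begin{proof}
  By Proposition~\ref{prop:translation} and Corollary~\ref{cor:criterion}, every law holds in $\Lat(H)$ for every complex Hilbert space $H$. If $H$ is infinite-dimensional then $H\cong\ell^2\otimes H$, so $\Lat(\ell^2)$ embeds in $\Lat(H)$ and no other identities hold there. Extension and restriction of scalars give embeddings of ortholattices, in both directions, between the real case and each of the other two.

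  The projections of a von Neumann algebra $M$ on $H$ form a sub-ortholattice of $\Lat(H)$, and so satisfy all laws. If $M$ is not finite, it has a nonzero properly infinite direct summand, which contains $B(\ell^2)$ as a unital von Neumann subalgebra. So $\Lat(\ell^2)$ embeds in a quotient of the projection lattice of $M$.
\end{proof}

Together with~\cite{dhmw,herrmann}, this shows that the projection lattice of every factor has a decidable equational theory.

The bound in Lemma~\ref{lem:termination} is polynomial, and this gives more than decidability. Write $\exists\R$ for the class of problems that reduce in polynomial time to the existential theory of $\R$. By a \emph{real certificate} we mean a list of polynomially many real numbers that is checked in polynomial time by a machine with exact real arithmetic and comparisons. We use three known results.
\begin{itemize}
  \item A problem is in $\exists\R$ if its positive instances are exactly those having a real certificate~\cite{ehm}.
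  \item Infeasibility of a semidefinite program with real data has real certificates~\cite{ramana}.
  \item Every problem in $\exists\R$ can be solved in polynomial space~\cite{canny}.
\end{itemize}

\begin{theorem}\label{thm:complexity}
  Both the set of laws and its complement are in $\exists\R$. In particular, the laws can be recognised in polynomial space.
\end{theorem}
\begin{proof}
  Form the system used in the proof of Theorem~\ref{thm:main}. By Lemma~\ref{lem:termination}, a sequence of moves is described by polynomially many real numbers. It can be checked by Gaussian elimination, provided that each matrix claimed to be positive comes with a factorisation $C^\dag C$. By Corollary~\ref{cor:criterion}, the laws are certified by sequences ending with $B_o=0$.

  The other identities are certified by sequences ending in a normal system with $B_o\neq0$, so it remains to certify normality. The absence of dagger moves is a matter of linear algebra. A kernel move at $\tau$ exists exactly when some self-adjoint $N\in\cN_{\tau\tau}$ has $N\geq0$ and $\tr N=1$. Let $\Pi$ be the projection onto $\ker B_\tau$. After rescaling, a polar move at $\tau\neq o$ exists exactly when some self-adjoint $N\in\cN_{\tau\tau}$ and some $c\geq0$ satisfy
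  \[
    N+cB_\tau^\dag B_\tau\geq0\qquad\text{and}\qquad\tr\big((N+cB_\tau^\dag B_\tau)\Pi\big)=1.
  \]
  On separating real and imaginary parts, both conditions become semidefinite programs, whose infeasibility has real certificates.
\end{proof}

By comparison, for fixed $n\geq3$ the identities that fail in $\Lat(\C^n)$ form an $\exists\R$-complete set~\cite{herrmannziegler}. So unless $\exists\R$ is closed under complement, the logic of $\ell^2$ is strictly easier than that of $\C^3$. We do not know whether it is decidable in polynomial time.

\section{Dagger kernels of operators}\label{sec:operators}

The method is not confined to subspaces. An \emph{operator term} is built from variables and scalars in $\Q(i)$ by addition, composition, the dagger, and a unary operation $\kappa$. The variables range over bounded operators on $\ell^2$, and $\kappa(f)=kk^\dag$ for a dagger kernel $k$ of $f$.

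\begin{theorem}\label{thm:operators}
  There is an algorithm that decides whether two operator terms agree for all values of their variables.
\end{theorem}
\begin{proof}
  It suffices to decide whether an operator term can be nonzero. A self-adjoint operator of norm at most $2$ is of the form $u+u^\dag$ with $u$ unitary. So any finitely many operators can be written as $\lambda(u_j+u_j^\dag+iv_j+iv_j^\dag)$, with unitaries $u_j,v_j$ and one real number $\lambda$. Substitute these expressions, and push all daggers onto the variables, using $\kappa(t)^\dag=\kappa(t)$. The variables now range over unitaries, and the scalars are polynomials in $\lambda$. Below, $t^\dag$ stands for the term obtained by pushing the dagger inwards. It has the same length as $t$ if we count $u^\dag$ as one symbol.

  We build a system recursively. Each vertex is labelled by a term, and its matrix $B$ has two rows, intended to parametrise the graph of that term. The table describes the matrices by their action on a typical element of $X_\sigma$.
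  \[
  \begin{array}{c|c|c|l}
    \text{label} & \text{element} & \text{image under }B & \text{children, with image under }A\\ \hline
    \text{scalar }c & (x) & (x,cx) & \\
    u & (x,y) & (x,y) & \\
    u^\dag & (x,y) & (y,x) & \\
    s+t & (x,y,z) & (x,y+z) & s\text{ with }(x,y);\quad t\text{ with }(x,z)\\
    st & (x,y,z) & (x,z) & t\text{ with }(x,y);\quad s\text{ with }(y,z)\\
    \kappa(t) & (x,y) & (x+y,x) & t\text{ with }(x,0);\quad t^\dag\text{ with }(y)
  \end{array}
  \]
  At the root, and at the child $t^\dag$ of each vertex $\kappa(t)$, keep only the second row of $B$. Put $\cN_{\sigma\rho}=\C\diag(1,-1)$ when the labels of $\sigma$ and $\rho$ both lie in $\{u,u^\dag\}$ for some variable $u$, and $\cN_{\sigma\rho}=0$ otherwise.

  Fix $\lambda$. Given unitaries on $\ell^2$, let $X_\sigma$ be $\ell^2$ at a scalar, and the graph of $u$ at the vertices $u$ and $u^\dag$. At $s+t$, $st$ and $\kappa(t)$, take respectively
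  \[
    \{(x,sx,tx)\mid x\in\ell^2\},\qquad\{(x,tx,stx)\mid x\in\ell^2\},\qquad\ker t\times(\ker t)^\perp.
  \]
  This is a model, since $(\ker t)^\perp$ is the closed image of $t^\dag$. It is a solution if the term at the root is nonzero.

  Conversely, take a solution in $\ell^2$. For each variable $u$, orthogonality says that the spaces $X_\sigma$ at the vertices $u$ and $u^\dag$ together span the graph of an isometry between two subspaces. Extend it to a unitary $u$ on $\ell^2\oplus\ell^2\cong\ell^2$. By induction from the leaves, all pairs in the third column of the table lie in the graph of the label. For sums and composites this follows from density, because graphs of bounded operators are closed. For $\kappa(t)$, density gives $tx=0$ and places $y$ in the closed image of $t^\dag$, so that $\kappa(t)(x+y)=x$. Hence the term at the root is nonzero.

  So the original term can be nonzero exactly when the system has a solution for some $\lambda$. Lemma~\ref{lem:firstorder} and Tarski's theorem decide this.
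\end{proof}

We do not know whether Theorem~\ref{thm:operators} survives if polar decomposition itself is added as an operation.

\section{Finite axiomatisability}\label{sec:axioms}

Although the laws are decidable, any axiomatisation by identities must be infinite.

\begin{theorem}\label{thm:nofinitebasis}
  No finite set of laws implies all laws.
\end{theorem}

The proof uses a family of laws due to Godowski~\cite{godowski}. Put $a\to b=a^\perp\vee(a\wedge b)$, and write $P_a$ for the orthogonal projection onto $a$. A vector $v$ lies in $a\to b$ exactly when $P_av\in b$. As usual, $s\leq t$ abbreviates the identity $s\wedge t=s$.

\begin{lemma}[Godowski]\label{lem:godowski}
  For each $n\geq2$, the following is a law:
  \begin{equation}\label{eq:godowski}
    (a_1\to a_2)\wedge\cdots\wedge(a_{n-1}\to a_n)\wedge(a_n\to a_1)\;\leq\;a_2\to a_1.
  \end{equation}
\end{lemma}
\begin{proof}
  Let $v$ lie in the left-hand side, and read indices modulo $n$. As $P_{a_j}v\in a_{j+1}$, we have $\norm{v-P_{a_{j+1}}v}\leq\norm{v-P_{a_j}v}$, with equality only if $P_{a_{j+1}}v=P_{a_j}v$. Going round the cycle forces equality throughout. So $P_{a_2}v=P_{a_1}v\in a_1$.
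\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nofinitebasis}]
  Let $\Sigma$ be a finite set of laws. If $K$ is a field in which $-1$ is not a sum of two squares, then the dot product on $K^3$ is anisotropic, and the subspaces of $K^3$ form an ortholattice $\Lat(K^3)$. We will find such a field for which $\Lat(K^3)$ satisfies $\Sigma$ but violates~\eqref{eq:godowski}.

  There is a first-order sentence $\varphi$ about fields $K$ saying that the dot product on $K^3$ is anisotropic and that $\Lat(K^3)$ satisfies $\Sigma$. It holds in $\R$, because $\Lat(\R^3)$ embeds in $\Lat(\C^3\otimes\ell^2)$. Hence it holds in every real closed field~\cite{tarski}. A field in which $-1$ is not a sum of squares embeds in a real closed field, and extension of scalars embeds the corresponding ortholattices, so $\varphi$ holds in all such fields. By compactness, there is $m\geq2$ such that $\varphi$ holds whenever $-1$ is not a sum of $m$ squares.

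  Pfister~\cite{pfister} showed that for each $r$ there is a field in which $-1$ is a sum of $2^r$ squares and no fewer. Choose such a field $K_0$ with $2^r>m$. It has characteristic zero, since $-1$ is a sum of two squares in every finite field. Let $K=K_0((\xi))$ be its field of Laurent series. Comparing terms of lowest order shows that $-1$ is not a sum of $m$ squares in $K$ either. So $\Lat(K^3)$ satisfies $\Sigma$.

  Choose $\alpha_1,\ldots,\alpha_k\in K_0$ with $\alpha_1=1$ and $\sum_j\alpha_j^2=0$. For $0\leq j\leq k$, the series $1+\xi^2(\alpha_1^2+\cdots+\alpha_j^2)$ has a square root $\gamma_j\in K$. For $1\leq j\leq k$ put $\beta_j=\xi\alpha_j/\gamma_{j-1}$ and $\beta_{k+j}=-\beta_j$. Then $1+\beta_j^2=\gamma_j^2/\gamma_{j-1}^2$, so in $K(i)$ we have
  \[
    \prod_{j=1}^{2k}(1+i\beta_j)=\prod_{j=1}^k(1+\beta_j^2)=\gamma_k^2/\gamma_0^2=1.
  \]
  Identify $K(i)$ with $K^2$, and define $y_1=1$ and $y_{j+1}=(1+i\beta_j)y_j$. Then $y_{2k+1}=y_1$, and the dot products satisfy $y_{j+1}\cdot y_j=y_j\cdot y_j$.

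  Let $v=(1,0,0)$, and let $a_j\subseteq K^3$ be the plane orthogonal to $(1,y_j)$. Then
  \[
    P_{a_j}v=v-\frac{(1,y_j)}{1+y_j\cdot y_j},
  \]
  so $v\in(a_j\to a_l)$ exactly when $y_l\cdot y_j=y_j\cdot y_j$. Hence $v$ lies in the left-hand side of~\eqref{eq:godowski} for $n=2k$. It does not lie in the right-hand side, because $y_1\cdot y_2=1$ whereas $y_2\cdot y_2=1+\xi^2$. Thus $\Sigma$ does not imply this law.
\end{proof}

\end{document}
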